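\documentclass[12pt]{amsart}

\usepackage{a4wide}
\usepackage{amsfonts}
\usepackage{amssymb}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}

\theoremstyle{definition}
\newtheorem{question}[subsection]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{The chromatic number of vector colourable graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every fixed real $k>2$ we determine, up to a factor of $n^{o(1)}$, the largest chromatic number of a vector $k$-colourable graph on $n$ vertices. For $k=3$ the answer is $n^{0.1578\ldots+o(1)}$. The new part is the upper bound, which shows that a construction of Feige, Langberg and Schechtman has the best possible exponent.
\end{abstract}

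\maketitle

\section{Introduction}

In \cite{KMS} Karger, Motwani and Sudan introduced a semidefinite relaxation of graph colouring. For real $k>2$ a graph is \emph{vector $k$-colourable} if its vertices can be assigned unit vectors $e_x$ in a Euclidean space so that
\begin{equation*}
\langle e_x,e_y\rangle \leq -\frac{1}{k-1} \textrm{ whenever } x \textrm{ and } y \textrm{ are adjacent.}
\end{equation*}
The vertices of a regular simplex show that every $k$-colourable graph has this property. Our subject is the converse: how many colours can a vector $k$-colourable graph on $n$ vertices need?

For integers $k \geq 3$ it is shown in \cite{KMS} that $n^{1-3/(k+1)+o(1)}$ colours suffice, and that a positive power of $n$ is sometimes necessary. Feige, Langberg and Schechtman \cite{FLS} found much stronger examples by sampling points from a sphere, and these left the exponent for $k=3$ between $0.157$ and $0.25$.

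Work on the upper bound has mostly been aimed at algorithms for $3$-colourable graphs. Arora, Chlamt\'a\v{c} and Charikar \cite{ACC} improved the analysis of Gaussian rounding by following its failure along walks in the graph, an idea recently taken much further in \cite{BHL,MM,NT,An}. The work closest to ours is that of Deguchi, Kawarabayashi, Yoneda and Yoneda \cite{DKYY}. By selecting Gaussian local maxima they colour $3$-colourable graphs with $O(n^{1/6+\epsilon})$ colours, and the same method gives them nearly tight bounds for vector $k$-colourable graphs. Using further semidefinite constraints they reach $O(n^{0.1537})$ for $3$-colourable graphs.

We find the exact exponent for vector colourings, for every $k$. For $M>1$ put
\begin{equation}\label{eqn.beta}
\beta(M):=\max_{0 \leq u<M}\frac{\log (1+u/M^2)}{\log \big((M+1)^2/(4(M-u))\big)}, \qquad \textrm{and let} \qquad \delta(k):=\beta\left(\frac{k}{k-2}\right).
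\end{equation}
The function $\beta$ is positive and continuous, and
\begin{equation*}
\delta(3)=\max_{0 \leq u<3}\frac{\log(1+u/9)}{\log(4/(3-u))}=0.1578\ldots.
\end{equation*}
\begin{theorem}\label{thm.upper}
Suppose that $k>2$ is fixed and $G$ is a vector $k$-colourable graph on $n$ vertices. Then $\chi(G) \leq n^{\delta(k)+o(1)}$.
\end{theorem}
This is matched by the graphs of \cite{FLS}. The construction and the method behind the next theorem are theirs; we include a proof because we need the precise exponent for all $k$.
\begin{theorem}\label{thm.lower}
Suppose that $k>2$ is fixed. Then for every $n$ there is a vector $k$-colourable graph $G$ on $n$ vertices whose independent sets have size at most $n^{1-\delta(k)+o(1)}$. In particular $\chi(G) \geq n^{\delta(k)-o(1)}$.
\end{theorem}
As in \cite{DKYY}, our independent sets come from local maxima of a Gaussian linear form. However, we first replace the vectors $e_x$ by new ones and attach a handicap to each edge, both supplied by a fixed point theorem. This reduces Theorem \ref{thm.upper} to a sharp inequality for one step of a stationary Markov chain coupled with Gaussian noise. The proof does not give a polynomial time algorithm.

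Logarithms are natural, $\gamma$ is the standard Gaussian measure on $\R^d$, and $\|W\|:=(\E|W|^2)^{1/2}$ for a random vector $W$. If $X$ and $Y$ are identically distributed random elements of a finite set $V$ and $\psi:V \rightarrow \R^d$, then we write
\begin{equation*}
P\psi(x):=\E[\psi(Y)\mid X=x] \quad \textrm{and} \quad \|\psi\|:=\|\psi(X)\|.
\end{equation*}
The operator $P$ is a contraction, and it is self-adjoint when $(X,Y)$ and $(Y,X)$ have the same law. Relative entropy and mutual information are denoted $D(\cdot\,\|\,\cdot)$ and $I(\cdot\,;\cdot)$. We use the chain rule, the data processing inequality and the variational formula for relative entropy freely.

In \S\ref{sec.upper} we state the inequality and deduce Theorem \ref{thm.upper}, and in \S\ref{sec.key} we prove it. Theorem \ref{thm.lower} is proved in \S\ref{sec.lower}, and \S\ref{sec.remarks} contains an application and two questions.

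\section{Proof of Theorem \ref{thm.upper}}\label{sec.upper}

The exponent (\ref{eqn.beta}) enters through the following result.
\begin{proposition}\label{prop.key}
Suppose that $X$ and $Y$ are identically distributed random elements of a set $V$ of size at most $n$, and $Z_1,\dots,Z_N$ are standard Gaussian vectors in $\R^d$ such that $X,Z_1,\dots,Z_N$ are independent. Suppose that $M>1$ and $\psi:V \rightarrow \R^d$ has $M\|\psi+P\psi\| \leq \|\psi-P\psi\|$, and write
\begin{equation*}
\Delta_j\psi:=\E[\psi(Y)-\psi(X) \mid X,Z_1,\dots,Z_{j-1}].
\end{equation*}
Then
\begin{equation*}
\Big(\frac{1}{\sqrt N}\sum_{j=1}^N\E\langle \psi(Y)-\psi(X),Z_j\rangle\Big)^2 \leq 2\beta(M)\log n\cdot\Big(1+\frac1N\Big)\cdot\frac1N\sum_{j=1}^N\|\Delta_j\psi\|^2.
\end{equation*}
\end{proposition}
We need two lemmas to apply it. The first produces functions satisfying its hypothesis.
\begin{lemma}\label{lem.filter}
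Suppose that $0<\rho<1$ and $1<M<(1+\rho)/(1-\rho)$. Then there are a positive integer $r$ and $c \in (0,1]$, depending only on $\rho$ and $M$, with the following property. If $P$ is a self-adjoint contraction on a Euclidean space and $\langle g,Pg\rangle \leq (c-\rho)\|g\|^2$, then $g':=((I-P)/2)^rg$ has
\begin{equation*}
\|g'-Pg'\|-M\|g'+Pg'\| \geq c\|g\|.
\end{equation*}
\end{lemma}
\begin{proof}
Put $\rho':=(M-1)/(M+1)<\rho$ and $\kappa:=(\rho-\rho')/3$. We may take $\|g\|=1$, so that the spectral measure $\nu$ of $g$ is a probability measure on $[-1,1]$. Provided $c \leq \kappa$ its mean is at most $\kappa-\rho$, and Markov's inequality applied to $1+\lambda$ gives $\nu([-1,2\kappa-\rho]) \geq \kappa$.

The function $q(\lambda):=(1-\lambda)^2-M^2(1+\lambda)^2$ is strictly decreasing on $[-1,1]$, vanishes at $-\rho'$ and is at least $-4M^2$. Hence
\begin{align*}
\|g'-Pg'\|^2-M^2\|g'+Pg'\|^2&=\int\Big(\frac{1-\lambda}{2}\Big)^{2r}q(\lambda)\,d\nu(\lambda)\\
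&\geq \kappa\, q(2\kappa-\rho)\Big(\frac{1+\rho-2\kappa}{2}\Big)^{2r}-4M^2\Big(\frac{1+\rho'}{2}\Big)^{2r}.
\end{align*}
Since $\rho-2\kappa>\rho'$ we may fix $r$ so that the last expression is some $c_0>0$. Dividing by $\|g'-Pg'\|+M\|g'+Pg'\| \leq 2+2M$ gives the lemma with $c:=\min\{\kappa,c_0/(2+2M)\}$.
\end{proof}
The second is a standard consequence of log-concavity.
\begin{lemma}\label{lem.convex}
Suppose that $\phi:\R^d \rightarrow \R$ is convex and Lipschitz, $\nu$ is a probability measure with $D(\nu\|\gamma)<\infty$ and $\int\phi\, d\nu \leq t$, and $\epsilon \in (0,1)$. Then
\begin{equation*}
\gamma(\phi \leq t) \geq \exp\Big(-\frac{D(\nu\|\gamma)+\log \epsilon^{-1}}{1-\epsilon}\Big).
\end{equation*}
\end{lemma}
\begin{proof}
The function $F(s):=\gamma(\phi \leq s)$ is non-decreasing, and it is log-concave because $\gamma$ is a log-concave measure \cite{Pr}. Also $\gamma(F\circ\phi \leq u) \leq u$ for $u \in [0,1]$, so $\int (F\circ\phi)^{\epsilon-1}d\gamma \leq \epsilon^{-1}$. Jensen's inequality and the variational formula now give
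\begin{equation*}
-(1-\epsilon)\log F(t) \leq \int \log\big((F\circ \phi)^{\epsilon-1}\big)\,d\nu \leq D(\nu\|\gamma)+\log\epsilon^{-1}.\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.upper}]
We may assume that $G$ has an edge. Discard the isolated vertices and let $V$ be the set of those which remain. Put $\rho:=1/(k-1)$, so that $(1+\rho)/(1-\rho)=k/(k-2)$, and let $e:V \rightarrow \R^d$ be a vector $k$-colouring.

Fix $M \in (1,k/(k-2))$ and $\epsilon \in (0,1/10)$, take $r$ and $c$ from Lemma \ref{lem.filter}, and set
\begin{equation*}
N:=\lceil \epsilon^{-1}\rceil, \quad \eta:=\frac{\epsilon c^2}{16}, \quad \zeta_0:=\min\Big\{\epsilon,\frac{c}{6r(1+M)}\Big\}, \quad L:=\frac{1+\eta^{-1/2}+(\eta\beta(M))^{-1/2}}{\zeta_0^2}.
\end{equation*}
None of these depends on $G$ or $n$. Finally put
\begin{equation*}
T:=\frac{(1+\epsilon)^2}{1-5\epsilon}\sqrt{2\beta(M)\log n}.
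\end{equation*}

\emph{Step 1: couplings.} Let $Z_1,\dots,Z_N$ be independent standard Gaussian vectors in $\R^d$. Partition $\R^d$ into finitely many cells of positive measure, let $\omega_j$ be the cell containing $Z_j$, and put $\omega:=(\omega_1,\dots,\omega_N)$ and $\overline{Z}_j:=\E[Z_j \mid \omega_j]$. We take the partition fine enough that $\|Z_j-\overline{Z}_j\| \leq 1$.

Let $\mathcal{M}'$ be the set of laws of triples $(X,Y,\omega)$ in which $X$ and $Y$ are adjacent vertices and $\omega$ has the law just described and is independent of $X$. Let $\mathcal{M} \subset \mathcal{M}'$ consist of those for which $(X,Y)$ and $(Y,X)$ have the same law. Both sets are polytopes. Call $m \in \mathcal{M}$ \emph{full} if $X$ takes every value in $V$ with positive probability; a uniformly random oriented edge independent of $\omega$ gives a full law $m_0$.

We extend each $m \in \mathcal{M}$ to a law of $(X,Y,Z_1,\dots,Z_N)$ by making $(Z_j)_j$ conditionally independent of $(X,Y)$ given $\omega$. We are then in the setting of Proposition \ref{prop.key}, and $\Delta_j\psi$ is a function of $X,\omega_1,\dots,\omega_{j-1}$, which we write as $\Delta_j\psi(X,\omega)$.

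To a full $m$ we associate the following functions on $V$:
\begin{equation*}
f:=\Big(\frac{I-P}{2}\Big)^re, \qquad p(x):=\Big(\eta+\frac1N\sum_{j=1}^N\E_\omega|\Delta_jf(x,\omega)|^2\Big)^{-1/2}, \qquad \psi:=pf.
\end{equation*}
Since $|f| \leq 1$ pointwise we have $1/3 \leq p \leq \eta^{-1/2}$. We also define
\begin{equation*}
\overline{\theta}_x(\omega):=\frac{1}{\sqrt N}\sum_{j=1}^N\Big(\overline{Z}_j-\frac{T}{\sqrt N}\,p(x)\Delta_jf(x,\omega)\Big)
\end{equation*}
and
\begin{equation*}
h_m(x,y,\omega):=\langle \psi(y)-\psi(x),\overline{\theta}_x(\omega)\rangle-LT(p(x)-p(y))^2.
\end{equation*}
The map $m \mapsto h_m$ is bounded and continuous on the set of full laws.

\emph{Step 2: for every full $m$ we have}
\begin{equation}\label{eqn.response}
\E_m h_m(X,Y,\omega) \leq -3\epsilon T.
\end{equation}
Write $\zeta:=\|p(X)-p(Y)\|$ and
\begin{equation*}
w:=\frac{1}{\sqrt N}\sum_{j}\E\langle\psi(Y)-\psi(X),Z_j\rangle, \qquad \sigma^2:=\frac1N\sum_j\|p(X)\Delta_jf\|^2=1-\eta\|p\|^2.
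\end{equation*}
Replacing $Z_j$ by $\overline{Z}_j$ does not change $w$. The vector $\Delta_j\psi-p(X)\Delta_jf$ is a conditional expectation of $(p(Y)-p(X))f(Y)$ and so has norm at most $\zeta$. As $\sigma \leq 1$ it follows that
\begin{equation}\label{eqn.size}
\frac1N\sum_j\|\Delta_j\psi\|^2 \leq (1+\zeta)^2
\end{equation}
and
\begin{equation}\label{eqn.payoff}
\E_mh_m=w-\frac TN\sum_j\E\langle\Delta_j\psi,p(X)\Delta_jf\rangle-LT\zeta^2 \leq w-T(\sigma^2-\zeta)-LT\zeta^2.
\end{equation}

Suppose first that $\zeta \geq \zeta_0$. Since $\E\langle\psi(X),Z_j\rangle=0$, the usual bound for the expected maximum of $n$ Gaussians gives $w \leq \eta^{-1/2}\sqrt{2\log n} \leq (\eta\beta(M))^{-1/2}T$. Also $\zeta \leq \eta^{-1/2}$, so (\ref{eqn.payoff}) is at most $-T$ by the choice of $L$.

Now suppose that $\zeta<\zeta_0$. The function $g:=pe$ has $\|g\|=\|p\| \geq 1/3$ and
\begin{equation*}
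\langle g,Pg\rangle \leq -\rho\,\E[p(X)p(Y)]=-\rho\big(\|p\|^2-\zeta^2/2\big) \leq (c-\rho)\|g\|^2,
\end{equation*}
so Lemma \ref{lem.filter} applies to it. If $|u| \leq 1$ pointwise then $\|P(pu)-pPu\| \leq \zeta$. Using this $r$ times shows that $\|g'-\psi\| \leq r\zeta/2$, and therefore
\begin{equation}\label{eqn.gap}
\|\psi-P\psi\|-M\|\psi+P\psi\| \geq c\|p\|-(1+M)r\zeta \geq c\|p\|/2.
\end{equation}
Thus Proposition \ref{prop.key} applies to $\psi$, and with (\ref{eqn.size}) it gives
\begin{equation*}
w \leq (1+\epsilon)^2\sqrt{2\beta(M)\log n}=(1-5\epsilon)T.
\end{equation*}
Moreover $\|\psi-P\psi\| \leq \|\Delta_j\psi\|$ for every $j$, so (\ref{eqn.size}) and (\ref{eqn.gap}) give $\|p\| \leq 4/c$, and hence $\sigma^2 \geq 1-\epsilon$. Putting these bounds into (\ref{eqn.payoff}) proves (\ref{eqn.response}).

\emph{Step 3: a fixed point.} For $m \in \mathcal{M}$ the law $\tilde m:=(1-s)m+sm_0$ is full. If $s>0$ is small enough then (\ref{eqn.response}) and boundedness give $\E_mh_{\tilde m} \leq -2\epsilon T$ for all $m \in \mathcal{M}$.

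Send $m$ to the set of $m' \in \mathcal{M}$ which maximize $\E_{m'}h_{\tilde m}$. This correspondence has a closed graph and non-empty convex values, so by Kakutani's theorem \cite{Ka} some $m$ belongs to its own image. From now on $f,p,\psi,\overline\theta$ and $h$ are the functions associated with $\tilde m$ for this $m$. We have
\begin{equation*}
\E_{m'}h \leq -2\epsilon T \textrm{ for all } m' \in \mathcal{M}.
\end{equation*}
The polytope $\mathcal{M}$ is cut out of $\mathcal{M}'$ by the linear equations saying that $(x,y)$ and $(y,x)$ are equally likely. By linear programming duality there are multipliers $b(x,y)=-b(y,x)$ such that $\E_{m'}[h(X,Y,\omega)+b(X,Y)] \leq -2\epsilon T$ for all $m' \in \mathcal{M}'$. Define convex functions
\begin{equation*}
\phi_x(\theta):=\max_{y \sim x}\big\{\langle\psi(y)-\psi(x),\theta\rangle+b(x,y)-LT(p(x)-p(y))^2\big\},
\end{equation*}
the maximum being over the neighbours of $x$. In $\mathcal{M}'$ we are free to take $X$ constant and $Y$ a neighbour depending arbitrarily on $\omega$. Hence
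\begin{equation}\label{eqn.every}
\E_\omega\phi_x(\overline\theta_x(\omega)) \leq -2\epsilon T \textrm{ for every } x \in V.
\end{equation}

\emph{Step 4: the colouring.} Fix $x \in V$. Let $a_j:=-TN^{-1/2}p(x)\Delta_jf(x,\omega)$, which is a function of $Z_1,\dots,Z_{j-1}$, and let $\nu_x$ be the law of $\theta_x:=N^{-1/2}\sum_j(Z_j+a_j)$. Given the earlier terms of this sum, $Z_j+a_j$ is Gaussian with mean $a_j$ and identity covariance. So by data processing, the chain rule and the definition of $p$,
\begin{equation*}
D(\nu_x\|\gamma) \leq \frac12\sum_j\E|a_j|^2 \leq \frac{T^2}{2}.
\end{equation*}
(This is the discrete form of the familiar entropy bound for Brownian motion with a drift; see \cite{Le}.) The function $\phi_x$ is $2\eta^{-1/2}$-Lipschitz and $\|\theta_x-\overline\theta_x\| \leq 1$, so for large $n$ (\ref{eqn.every}) gives $\int\phi_x\,d\nu_x \leq -\epsilon T$. By Lemma \ref{lem.convex} the set $K_x:=\{\phi_x \leq -\epsilon T\}$ has
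\begin{equation*}
\gamma(K_x) \geq \alpha:=\exp\Big(-\frac{T^2/2+\log\epsilon^{-1}}{1-\epsilon}\Big).
\end{equation*}
Sampling independently from $\gamma$, we find $\lceil\alpha^{-1}\log 2n\rceil$ points such that every $K_x$ contains one of them.

If $x$ and $y$ are adjacent and $\theta \in K_x \cap K_y$, then adding the $y$-term of $\phi_x(\theta)$ to the $x$-term of $\phi_y(\theta)$ shows that $L(p(x)-p(y))^2 \geq \epsilon$. We therefore obtain a proper colouring by giving $x$ the pair consisting of a sampled point in $K_x$ and the integer $\lfloor p(x)\sqrt{L/\epsilon}\rfloor$. The second entry takes a number of values bounded independently of $n$, so
\begin{equation*}
\chi(G) \leq n^{(1+O(\epsilon))\beta(M)+o(1)}.
\end{equation*}
Letting $\epsilon \rightarrow 0$ and $M \rightarrow k/(k-2)$ completes the proof.
\end{proof}

\section{Proof of Proposition \ref{prop.key}}\label{sec.key}

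Our one external tool here is Talagrand's transportation inequality.
\begin{theorem}[\cite{Ta}]\label{thm.talagrand}
Suppose that $\nu$ is a probability measure on $\R^d$. Then there are random vectors $\Theta$ and $\xi$, with laws $\nu$ and $\gamma$ respectively, such that $\|\Theta-\xi\|^2 \leq 2D(\nu\|\gamma)$. In particular, if $D(\nu\|\gamma)$ is finite then $|\E\Theta|^2 \leq 2D(\nu\|\gamma)$.
\end{theorem}
If $\|\psi-P\psi\|=0$ then $\|\psi\|=0$ and the proposition is trivial. Otherwise we rescale so that $\|\psi-P\psi\|=M$, and hence $\|\psi+P\psi\| \leq 1$. Throughout this section $U:=\psi(Y)-P\psi(X)$, so that
\begin{equation*}
\E[U \mid X]=0 \quad \textrm{and} \quad \|U\|^2=\|\psi\|^2-\|P\psi\|^2=\langle\psi+P\psi,\psi-P\psi\rangle \leq M.
\end{equation*}

Correlation between $U$ and a Gaussian vector has to be paid for out of the entropy of $Y$. The next lemma charges for it in two ways. The first is better while little is known about $U$, and the second is better afterwards. The first is related to the composition of covers along walks in \cite{ACC}, and its proof uses the sequential coupling of Marton \cite{Ma} and Talagrand \cite{Ta}.
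\begin{lemma}\label{lem.entropy}
Suppose that $\xi_1,\dots,\xi_J$ are standard Gaussian vectors in $\R^d$, jointly distributed with $(X,Y)$, such that $X,\xi_1,\dots,\xi_J$ are independent. Put $c_i:=\E\langle U,\xi_i\rangle$ and $U_i:=\E[U \mid X,\xi_{\leq i}]$. Then for $0 \leq l \leq J$ we have
\begin{equation*}
\sum_{i \leq l}\frac{c_i^2}{1+\|U_i\|^2}+\sum_{i>l}\frac{c_i^2}{M-\|U_{i-1}\|^2} \leq 2\log n,
\end{equation*}
where terms with $c_i=0$ are omitted.
\end{lemma}
\begin{proof}
Let $R:=I(Y;X,\xi_{\leq l})$. Since $Y$ takes at most $n$ values the chain rule gives
\begin{equation*}
R+\sum_{i>l}I(Y;\xi_i \mid X,\xi_{<i}) \leq \log n.
\end{equation*}
As $\xi_i$ is independent of $(X,\xi_{<i})$ we have $c_i=\E\langle U-U_{i-1},\E[\xi_i \mid X,Y,\xi_{<i}]\rangle$. The Cauchy--Schwarz inequality and the last part of Theorem \ref{thm.talagrand} then give
\begin{equation*}
c_i^2 \leq (M-\|U_{i-1}\|^2)\cdot 2I(Y;\xi_i \mid X,\xi_{<i}).
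\end{equation*}
It remains to show that $A:=\sum_{i \leq l}c_i^2/(1+\|U_i\|^2)$ is at most $2R$.

Let $\mathcal{C}$ be the class of pairs $(X',\Theta)$ such that $X'$ has the law of $X$, the sequence $\Theta=(\Theta_1,\dots,\Theta_l)$ has law $\gamma^{\otimes l}$, and $I(X';\Theta) \leq R$. On $\mathcal{C}$ consider the bounded functional
\begin{equation*}
\Lambda(X',\Theta):=\sum_{i \leq l}\frac{c_i}{1+\|U_i\|^2}\,\E\langle\psi(X'),\Theta_i\rangle.
\end{equation*}
The class is non-empty and is preserved by $\Theta \mapsto -\Theta$, so $\inf\Lambda+\sup\Lambda=0$.

Take any $(X',\Theta) \in \mathcal{C}$. For each $i$, couple the conditional law of $\Theta_i$ given $(X',\Theta_{<i})$ with $\gamma$ as in Theorem \ref{thm.talagrand}; these couplings can be chosen measurably \cite[Corollary 5.22]{Vi}. Use them, with fresh randomness each time, to generate $\xi_i'$ from $(X',\Theta_{\leq i})$. Write $\mathcal{F}_i$ for the $\sigma$-algebra generated by $(X',\Theta_{\leq i},\xi'_{\leq i})$. Then $\xi_i'$ is standard Gaussian and independent of $\mathcal{F}_{i-1}$, and by the chain rule
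\begin{equation}\label{eqn.transport}
\sum_{i \leq l}\|\Theta_i-\xi_i'\|^2 \leq 2I(X';\Theta) \leq 2R.
\end{equation}

In particular $(X',\xi'_{\leq l})$ has the law of $(X,\xi_{\leq l})$. With more fresh randomness generate $Y'$ from $(X',\xi'_{\leq l})$ so that $(X',Y',\xi'_{\leq l})$ has the law of $(X,Y,\xi_{\leq l})$, and let $U'$ and $U_i'$ be the corresponding copies of $U$ and $U_i$. By data processing $I(Y';\Theta) \leq I(Y';X',\xi'_{\leq l})=R$, so $(Y',\Theta)$ also lies in $\mathcal{C}$.

Put $g:=\psi+P\psi$, so that $\psi(X')+\psi(Y')=g(X')+U'$. Since $(\xi'_{i+1},\dots,\xi_l')$ is independent of $\mathcal{F}_i$ we have $\E[U' \mid \mathcal{F}_i]=U_i'$. Hence
\begin{align*}
\E\langle\psi(X')+\psi(Y'),\Theta_i\rangle&=\E\langle g(X')+U',\xi_i'\rangle+\E\langle g(X')+U',\Theta_i-\xi_i'\rangle\\
&=c_i+\E\langle g(X')+U_i',\Theta_i-\xi_i'\rangle.
\end{align*}
Now $\E[U_i' \mid X']=0$, so $\|g(X')+U_i'\|^2 \leq 1+\|U_i\|^2$. Multiplying by $c_i/(1+\|U_i\|^2)$, summing, and using the Cauchy--Schwarz inequality with (\ref{eqn.transport}), we get
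\begin{equation*}
\Lambda(X',\Theta)+\sup\Lambda \geq \Lambda(X',\Theta)+\Lambda(Y',\Theta) \geq A-\sqrt{2RA}.
\end{equation*}
The infimum of the left hand side over $\mathcal{C}$ is $0$, so $A \leq 2R$.
\end{proof}
For the lemma to give a sharp bound the Gaussians have to be revealed in the right order. We shall arrange that the squared norm of the conditional expectation of $U$ grows convexly. Among convex functions the linear ones are then extremal, and these produce (\ref{eqn.beta}).
\begin{lemma}\label{lem.calculus}
Suppose that $v:[0,S] \rightarrow [0,M]$ is continuous and convex with $v(0)=0$. Then
\begin{equation*}
\int_0^S\frac{ds}{M^2+v(s)} \leq \beta(M)\int_0^S\max\Big\{\frac{1}{1+v(s)},\frac{1}{M-v(s)}\Big\}ds.
\end{equation*}
\end{lemma}
\begin{proof}
Put
\begin{equation*}
F(t):=\beta(M)\max\Big\{\frac1{1+t},\frac1{M-t}\Big\}-\frac{1}{M^2+t},
\end{equation*}
which is bounded below on $[0,M)$. The two terms in the maximum cross at $u_0:=(M-1)/2$, so for $u_0 \leq u<M$ we have
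\begin{equation*}
\int_0^uF(t)dt=\beta(M)\log\frac{(M+1)^2}{4(M-u)}-\log\Big(1+\frac u{M^2}\Big) \geq 0.
\end{equation*}
On $[0,u_0]$ the function $(1+t)F(t)$ is decreasing, so there $F$ can change sign only from positive to negative. It follows that $F(0) \geq 0$ and $\int_0^uF \geq 0$ for all $u \in [0,M]$.

We must show that $\int_0^SF(v(s))ds \geq 0$. The function $v$ vanishes on some interval $[0,s_1]$, which contributes $s_1F(0) \geq 0$. On $[s_1,S]$ it is strictly increasing with a concave inverse, whose derivative $q$ is non-increasing. This interval contributes
\begin{equation*}
\int_0^{v(S)}F(t)q(t)dt=\int_0^\infty\int_{\{q>\lambda\}}F(t)\,dt\,d\lambda,
\end{equation*}
which is non-negative because each non-empty set $\{q>\lambda\}$ is an interval starting at $0$.
\end{proof}
\begin{proof}[Proof of Proposition \ref{prop.key}]
Write $w_j:=\E\langle U,Z_j\rangle=\E\langle\psi(Y)-\psi(X),Z_j\rangle$ and $v_j:=\|\E[U \mid X,Z_{\leq j}]\|^2$, so that $\|\Delta_j\psi\|^2=M^2+v_{j-1}$. We may assume that $S:=\sum_jw_j^2$ is positive.

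Using Brownian bridges independent of everything else, write $Z_j=B_j(1)$ where $B_1,\dots,B_N$ are independent Brownian motions in $\R^d$. For $\tau \in [0,1]^N$ let
\begin{equation*}
\Phi(\tau):=\big\|\E[U \mid X,B_1(\tau_1),\dots,B_N(\tau_N)]\big\|^2.
\end{equation*}
By the Markov property the conditional expectation is unchanged if we also condition on earlier values of the $B_j$. Expand $\E[U \mid X,Z_1,\dots,Z_N]$ in Hermite polynomials with coefficients depending on $X$, and let $H_a$ be the part having degree $a_j$ in $Z_j$ for each $j$. Then $H_0=\E[U \mid X]=0$ and
\begin{equation*}
\Phi(\tau)=\sum_{a}\|H_a\|^2\tau_1^{a_1}\cdots\tau_N^{a_N}.
\end{equation*}
So $\Phi$ is continuous, non-decreasing in each coordinate and at most $M$, and $\Phi(0)=0$. Since the coefficients are non-negative, $\Phi$ is also convex along every line segment on which all coordinates are non-decreasing.

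By a \emph{schedule} we mean a coordinatewise non-decreasing map $\tau:[0,S] \rightarrow [0,1]^N$ such that $\sum_jw_j^2\tau_j(s)=s$ for all $s$, and $\tau_j \equiv 0$ whenever $w_j=0$. Schedules are uniformly Lipschitz and form a compact set in the uniform norm, so there is one which maximizes
\begin{equation*}
Q(\tau):=\int_0^S\frac{ds}{M^2+\Phi(\tau(s))}.
\end{equation*}
Fix such a $\tau$ and put $v(s):=\Phi(\tau(s))$. Comparison with the schedule which raises the coordinates one at a time, in their natural order, shows that
\begin{equation}\label{eqn.natural}
\sum_j\frac{w_j^2}{M^2+v_j} \leq Q(\tau).
\end{equation}
Furthermore $v$ is convex. If not, there would be an interval on whose interior $v$ lies strictly above its chord. Replacing $\tau$ on this interval by the linear interpolation of its end values would give a schedule for which $v$ lies on or below the chord, and this would increase $Q$.

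Let $s_0$ be the point where $v$ equals $(M-1)/2$, or $S$ if there is none, and take a partition of $[0,S]$ having $s_0$ as a division point. For each interval $[s,s']$ of the partition in turn, list the standard Gaussian vectors
\begin{equation*}
\frac{B_j(\tau_j(s'))-B_j(\tau_j(s))}{\sqrt{\tau_j(s')-\tau_j(s)}} \quad \textrm{for those } j \textrm{ with } \tau_j(s')>\tau_j(s).
\end{equation*}
Apply Lemma \ref{lem.entropy} to the resulting sequence. The displayed vector has $c_i^2=w_j^2(\tau_j(s')-\tau_j(s))$, and these numbers sum over $j$ to $s'-s$. The corresponding $\|U_{i-1}\|^2$ and $\|U_i\|^2$ lie in $[v(s),v(s')]$. Hence
\begin{equation*}
\sum_{[s,s'] \subset [0,s_0]}\frac{s'-s}{1+v(s')}+\sum_{[s,s'] \subset [s_0,S]}\frac{s'-s}{M-v(s)} \leq 2\log n.
\end{equation*}
Letting the mesh tend to zero and using Fatou's lemma we obtain
\begin{equation*}
\int_0^S\max\Big\{\frac{1}{1+v(s)},\frac{1}{M-v(s)}\Big\}ds \leq 2\log n,
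\end{equation*}
so $Q(\tau) \leq 2\beta(M)\log n$ by Lemma \ref{lem.calculus}. By the Cauchy--Schwarz inequality and (\ref{eqn.natural}),
\begin{equation*}
\Big(\frac{1}{\sqrt N}\sum_jw_j\Big)^2 \leq 2\beta(M)\log n\cdot\frac1N\sum_j(M^2+v_j).
\end{equation*}
Finally $\sum_j(M^2+v_j)=v_N+\sum_j\|\Delta_j\psi\|^2$ and $v_N \leq M^2 \leq N^{-1}\sum_j\|\Delta_j\psi\|^2$, which gives the stated bound.
\end{proof}

\section{Proof of Theorem \ref{thm.lower}}\label{sec.lower}

We follow \cite{FLS}, arranging the sampling argument in the manner of Kleitman and Winston \cite{KW}. Put $\rho:=1/(k-1)$ and let $\sigma$ be the uniform probability measure on $S^{d-1}$. Call $x,y \in S^{d-1}$ adjacent if $\langle x,y\rangle \leq -\rho$, and write $\Gamma(x)$ for the set of points adjacent to $x$. The \emph{edge density} of a set of positive measure is the probability that two independent uniform points of it are adjacent. We need the following case of the Baernstein--Taylor rearrangement inequality.
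\begin{theorem}[\cite{BT}; see also \cite{FS}]\label{thm.cap}
Among the measurable subsets of $S^{d-1}$ of a given positive measure, a spherical cap has the least edge density.
\end{theorem}
\begin{proof}[Proof of Theorem \ref{thm.lower}]
Let $M:=k/(k-2)$ and $\delta:=\delta(k)$, and let $u \in (0,M)$ attain the maximum in (\ref{eqn.beta}). Put $\tau:=\sqrt{u/(M^2+u)}$ and $\lambda(t):=(\rho+t^2)/(1-t^2)$. Since $\rho=(M-1)/(M+1)$ we have
\begin{equation*}
\frac{1}{1-\tau^2}=1+\frac u{M^2} \quad \textrm{and} \quad (1-\tau^2)(1-\lambda(\tau)^2)=\frac{4(M-u)}{(M+1)^2};
\end{equation*}
in particular $\lambda(\tau)<1$. We may therefore choose $d=d(n)$ so that
\begin{equation*}
(1-\tau^2)^{d/2}=n^{-\delta+o(1)} \quad \textrm{and} \quad (1-\lambda(\tau)^2)^{d/2}=n^{\delta-1+o(1)}.
\end{equation*}
Recall that $\sigma(x_1 \geq t)=(1-t^2)^{d/2+o(d)}$ for fixed $t \in (0,1)$. Thus $\alpha:=\sigma(x_1 \geq \tau)=n^{-\delta+o(1)}$.

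We claim that there is some $\kappa=n^{\delta-1-o(1)}$ such that every set of measure at least $\alpha$ has edge density at least $\kappa$. By Theorem \ref{thm.cap} it is enough to consider independent uniform points $x,y$ of a cap of measure at least $\alpha$ centred on the first coordinate axis. Fix $t \in (\tau,1)$ with $\lambda(t)<1$. With probability $1-o(1)$ we have $|x_1|,|y_1| \leq t$. Given $x_1$ and $y_1$, the remaining coordinates of $x$ and $y$ point in independent uniform directions of $S^{d-2}$, and these have inner product at most $-\lambda(t)$ with probability $(1-\lambda(t)^2)^{d/2+o(d)}$. When both events occur $\langle x,y\rangle \leq t^2-(1-t^2)\lambda(t)=-\rho$. Letting $t$ decrease to $\tau$ proves the claim.

Let $G$ be the graph induced on independent uniform points $z_1,\dots,z_n$ of $S^{d-1}$; it is vector $k$-colourable by definition. Given an independent set $I$ of $G$, start with $C:=S^{d-1}$ and repeat the following for as long as $\sigma(C) \geq \alpha$. Put
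\begin{equation*}
C':=\{x \in C:\sigma(\Gamma(x) \cap C)<\kappa\sigma(C)/2\}.
\end{equation*}
\begin{enumerate}
\item If some $z_i \in I$ lies outside $C'$, record $i$ and replace $C$ by $C \setminus \Gamma(z_i)$.
\item Otherwise record $0$ and replace $C$ by $C'$.
\end{enumerate}
We have $I \subset C$ throughout. A step of the first kind multiplies $\sigma(C)$ by at most $1-\kappa/2$. In a step of the second kind the claim shows that $\sigma(C')<\alpha$ or $\sigma(C') \leq \sigma(C)/2$. So the process stops within $q:=\lceil 2\kappa^{-1}\log\alpha^{-1}\rceil+1$ steps, and there are at most $(n+2)^q$ possible records.

For a fixed record the final set $C$ depends only on the points which the record names. Condition on these points. If $\sigma(C)<\alpha$ then the number $W$ of other sample points in $C$ has $\E 2^W \leq e^{\alpha n}$. By Markov's inequality and a union bound, with positive probability $W \leq 2\alpha n+2q\log(n+2)$ for every record with $\sigma(C)<\alpha$. In that event every independent set has size at most
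\begin{equation*}
q+2\alpha n+2q\log(n+2)=n^{1-\delta+o(1)}.\qedhere
\end{equation*}
\end{proof}

\section{Concluding remarks}\label{sec.remarks}

Alon and Kahale \cite{AK} showed that a graph on $n$ vertices with Lov\'asz number $\vartheta(G) \geq n/k+m$, where $k \geq 3$ is a fixed integer, has an independent set of size $m^{3/(k+1)-o(1)}$. They did so by finding a vector $k$-colourable induced subgraph on at least $m$ vertices. Applying Theorem \ref{thm.upper} to this subgraph gives an independent set of size $m^{1-\delta(k)-o(1)}$, so for $k=3$ their exponent $3/4$ becomes $0.842\ldots$.

The arguments of \cite{KMS}, \cite{AK} and \cite{DKYY} are algorithmic. In ours, once $\psi$, $b$ and $p$ are known, the colouring is found by sampling Gaussian vectors. We do not know how to find these functions efficiently.
\begin{question}
Suppose that $k>2$ and $\epsilon>0$ are fixed. Can every vector $k$-colourable graph on $n$ vertices be coloured with $O(n^{\delta(k)+\epsilon})$ colours in polynomial time?
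\end{question}
A vector colouring is \emph{strict} if $\langle e_x,e_y\rangle=-1/(k-1)$ on every edge. The least $k$ for which one exists is the Lov\'asz number of the complement \cite{KMS}, so Theorem \ref{thm.upper} gives $\chi(G) \leq n^{\delta(k)+o(1)}$ whenever $\vartheta(\overline G) \leq k$. The colourings in \S\ref{sec.lower} are not strict.
\begin{question}
For fixed $k>2$, are there graphs $G$ on $n$ vertices with $\vartheta(\overline G) \leq k$ and $\chi(G) \geq n^{\delta(k)-o(1)}$?
\end{question}

\begin{thebibliography}{DKYY26}

\bibitem[ACC06]{ACC}
S.~Arora, E.~Chlamt\'a\v{c}, and M.~Charikar.
New approximation guarantee for chromatic number.
In \emph{Proceedings of the 38th ACM Symposium on Theory of Computing}, pages 215--224, 2006.

\bibitem[AK98]{AK}
N.~Alon and N.~Kahale.
Approximating the independence number via the $\vartheta$-function.
\emph{Math. Programming}, 80:253--264, 1998.

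\bibitem[Ana26]{An}
E.~Anand.
Coloring 3-colorable graphs with $O(n^{4/23})$ colors via a Gaussian-cover recursion.
arXiv:2610.01071, 2026.

\bibitem[BHL26]{BHL}
N.~Bansal, N.~Huang, and E.~Lee.
Improved SDP-based algorithm for coloring 3-colorable graphs.
arXiv:2602.05904, 2026.

\bibitem[BT76]{BT}
A.~Baernstein~II and B.~A. Taylor.
Spherical rearrangements, subharmonic functions, and $*$-functions in $n$-space.
\emph{Duke Math. J.}, 43:245--268, 1976.

\bibitem[DKYY26]{DKYY}
K.~Deguchi, K.~Kawarabayashi, H.~Yoneda, and M.~Yoneda.
An $O(n^{0.1537})$-coloring algorithm for 3-colorable graphs.
arXiv:2610.35859, 2026.

\bibitem[FLS04]{FLS}
U.~Feige, M.~Langberg, and G.~Schechtman.
Graphs with tiny vector chromatic numbers and huge chromatic numbers.
\emph{SIAM J. Comput.}, 33:1338--1368, 2004.

\bibitem[FS02]{FS}
U.~Feige and G.~Schechtman.
On the optimality of the random hyperplane rounding technique for MAX CUT.
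\emph{Random Structures Algorithms}, 20:403--440, 2002.

\bibitem[Kak41]{Ka}
S.~Kakutani.
A generalization of Brouwer's fixed point theorem.
\emph{Duke Math. J.}, 8:457--459, 1941.

\bibitem[KMS98]{KMS}
D.~Karger, R.~Motwani, and M.~Sudan.
Approximate graph coloring by semidefinite programming.
\emph{J. ACM}, 45:246--265, 1998.

\bibitem[KW82]{KW}
D.~J. Kleitman and K.~J. Winston.
On the number of graphs without 4-cycles.
\emph{Discrete Math.}, 41:167--172, 1982.

\bibitem[Leh13]{Le}
J.~Lehec.
Representation formula for the entropy and functional inequalities.
\emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 49:885--899, 2013.

\bibitem[Mar86]{Ma}
K.~Marton.
A simple proof of the blowing-up lemma.
\emph{IEEE Trans. Inform. Theory}, 32:445--446, 1986.

\bibitem[MM26]{MM}
K.~Makarychev and Y.~Makarychev.
Sharper Gaussian covers in the Bansal--Huang--Lee coloring framework.
arXiv:2609.40136, 2026.

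\bibitem[NT26]{NT}
I.~Narang and Y.~Tang.
Improved SDP coloring of 3-colorable graphs from recursive Gaussian certificates.
arXiv:2609.33684, 2026.

\bibitem[Pr\'e73]{Pr}
A.~Pr\'ekopa.
On logarithmic concave measures and functions.
\emph{Acta Sci. Math. (Szeged)}, 34:335--343, 1973.

\bibitem[Tal96]{Ta}
M.~Talagrand.
Transportation cost for Gaussian and other product measures.
\emph{Geom. Funct. Anal.}, 6:587--600, 1996.

\bibitem[Vil09]{Vi}
C.~Villani.
\emph{Optimal transport: old and new}.
Springer, Berlin, 2009.

\end{thebibliography}

\end{document}
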